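\documentclass[10pt,a4paper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,enumitem}
\usepackage[linktocpage]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CG}{\mathcal G}
\newcommand{\CH}{\mathcal H}
\newcommand{\CF}{\mathcal F}
\newcommand{\CP}{\mathcal P}
\newcommand{\GU}{\CG^{(0)}}
\newcommand{\T}{\mathbb T}
\newcommand{\Sph}{\mathbb S}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title[Supramenability and growth]{Supramenability and Growth:\\ Trees in Products of Groups and Amenability of Groupoids}
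\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the direct product of any two finitely generated groups of exponential growth contains a bi-Lipschitz copy of the infinite binary tree. Hence a finitely generated group has subexponential growth if and only if its square is supramenable. This settles Rosenblatt's question on the growth of supramenable groups up to taking squares, and outright for branch groups. We also show that Monod's fixed-point property for cones is equivalent to local subexponential growth. Finally, every fiberwise supramenable \'etale groupoid is topologically amenable, which answers a question of Liu, Ma and Wu.
\end{abstract}
\maketitle

\section{Introduction}

A group $\Gamma$ is \emph{supramenable} if none of its nonempty subsets is paradoxical. In F\o lner form, this says that for every nonempty $E\subseteq\Gamma$, every finite $K\subseteq\Gamma$ and every $\eps>0$, some nonempty finite $F\subseteq E$ satisfies
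\begin{equation}\label{eq:folner}
 |KF\cap E|\leq(1+\eps)|F|.
\end{equation}
Rosenblatt \cite{Ro} introduced the notion in 1974. He proved that $\Gamma$ is supramenable if it has \emph{local subexponential growth}, that is, if all its finitely generated subgroups grow subexponentially. Two questions have accompanied the subject since then (see \cite{Ro,Wa,KMR}).
\begin{enumerate}[label=(Q\arabic*)]
\item Does every supramenable group have local subexponential growth?
\item Is a direct product of two supramenable groups supramenable?
\end{enumerate}

Kellerhals--Monod--R\o rdam \cite{KMR} showed that supramenability fails exactly when the binary tree has an injective Lipschitz map into the group. So (Q1) asks whether exponential growth always produces a tree. Questions of this kind were also raised by Benjamini--Schramm \cite{BS} and de Cornulier--Tessera \cite{CT}. The known positive answers use more than growth. They use nonamenability \cite{BS}, or a free subsemigroup, as for solvable and elementary amenable groups \cite{Ro,Ch,CT}.

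Supramenability has recently entered the study of comparison. Building on the matching method of Glasner--Liu \cite{GL}, Liu--Ma--Wu \cite{LMW} imposed \eqref{eq:folner} on the source fibers of an \'etale groupoid and called the resulting property \emph{fiberwise supramenability}. They proved that it makes the type semigroup of an ample groupoid almost unperforated, and that it follows from local subexponential growth. They left open whether it implies topological amenability, which Austad--B\"onicke \cite{AB} had derived from subexponential growth.

Our main result produces trees from growth alone.

\begin{mainthm}\label{thm:A}
Let $\Gamma_1$ and $\Gamma_2$ be finitely generated groups of exponential growth. Then the infinite binary tree has a bi-Lipschitz embedding into $\Gamma_1\times\Gamma_2$. In particular, $\Gamma_1\times\Gamma_2$ is not supramenable.
\end{mainthm}

Exponential growth gives a tree of geodesics that branches at most levels, but this tree may have arbitrarily long stretches with little branching. We cross such a stretch in one factor while branching temporarily in the other, and afterwards undo the temporary branching. The temporary tree has bad stretches of its own, and these are crossed in the same way with the two factors exchanged.

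The second result concerns a strengthening of supramenability in which sets are replaced by bounded functions. Monod \cite{Mo} proved that it is equivalent to a fixed-point property for convex cones, and asked whether a group of exponential growth can have it. Invariant integrals are defined in Section~\ref{sec:integrals}.

\begin{mainthm}\label{thm:B}
Every nonzero bounded function $f\geq0$ on a group $\Gamma$ has an invariant integral if and only if $\Gamma$ has local subexponential growth. Thus the fixed-point property for cones is equivalent to local subexponential growth.
\end{mainthm}

The third result answers the question in \cite{LMW}. It needs no countability assumption, and the groupoid need not be ample or minimal.

\begin{mainthm}\label{thm:C}
A fiberwise supramenable locally compact Hausdorff \'etale groupoid with compact unit space is topologically amenable.
\end{mainthm}

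Example~\ref{eg:growth} shows that such a groupoid can have exponential growth, so Theorem~\ref{thm:C} goes beyond \cite{AB}. Theorem~\ref{thm:A} has the following consequences, which are proved in Section~\ref{sec:app}.

\begin{maincor}\label{cor:D}
\begin{enumerate}
\item A product $\Gamma_1\times\Gamma_2$ is supramenable if and only if both factors are supramenable and at least one has local subexponential growth.
\item A group $\Gamma$ has local subexponential growth if and only if $\Gamma\times\Gamma$ is supramenable. In particular, \textup{(Q1)} and \textup{(Q2)} have the same answer.
\item A finitely generated branch group is supramenable if and only if it has subexponential growth.
\end{enumerate}
\end{maincor}

\begin{maincor}\label{cor:E}
No finitely generated group of exponential growth embeds quasi-isometrically into a uniformly convex Banach space.
\end{maincor}

\begin{rmk}
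We do not settle (Q1) itself, since the proof of Theorem~\ref{thm:A} needs both factors.

Several ingredients come from earlier work. The tree of normal forms, and the flow on it used for Theorem~\ref{thm:B}, go back to Lyons \cite{Ly}. The weights in Section~\ref{sec:spread} resemble those used by Miller \cite{Mi} to avoid forbidden words. The removal of F\o lner sets in Section~\ref{sec:groupoids} follows Connes--Feldman--Weiss \cite{CFW} and Kaimanovich \cite{Ka}. A related reduction from weighted to unweighted F\o lner sets appears in Elek \cite{El}.
\end{rmk}

\section{Preliminaries}\label{sec:prelim}

\subsection{Growth and normal forms}
Let $\Gamma$ have a finite symmetric generating set $S$. We write $|g|$ for the word length, $d(g,h)=|g^{-1}h|$ for the metric, $B(x,r)$ for closed balls, and $\Sph_n=\{g:|g|=n\}$. The sequence $|\Sph_n|$ is submultiplicative. Hence $\lambda=\lim_n|\Sph_n|^{1/n}$ exists, and
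\begin{equation}\label{eq:fekete}
 |\Sph_n|\geq\lambda^n\qquad(n\geq1).
\end{equation}
Exponential growth means that $\lambda>1$.

Order $S$. The \emph{normal form} of $g$ is the lexicographically first geodesic word that represents it. Every subword of a normal form is a normal form.

\subsection{Supramenability and trees}
Let $\T$ be the rooted binary tree of finite words in $\{0,1\}$, with root $\varnothing$ and path metric $d_\T$. Let $\T_n$ be its part of depth at most $n$. We include a short proof of the criterion from \cite{KMR}.

\begin{prop}\label{prop:KMR}
A group is not supramenable if and only if there is an injective Lipschitz map from $\T$ into one of its finitely generated subgroups.
\end{prop}
\begin{proof}
Given such a map $\varphi$, put $E=\varphi(\T)^{-1}$ and let $K$ be a large ball in the subgroup. Passing to children shows that $|KF\cap E|\geq2|F|$ for all finite $F\subseteq E$.

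Conversely, suppose that \eqref{eq:folner} fails for $E$, $K$ and $\eps$. By iteration, there is $j$ with $|K^jF\cap E|\geq3|F|$ for all finite $F\subseteq E$. Hall's theorem gives injections $\alpha_0,\alpha_1,\alpha_2\colon E\to E$ with disjoint ranges and $\alpha_i(x)\in K^jx$. Fix $x\in\alpha_2(E)$. Then
\[
 a_1\cdots a_n\longmapsto x\,\bigl(\alpha_{a_n}\circ\cdots\circ\alpha_{a_1}(x)\bigr)^{-1}
\]
is an injective Lipschitz map from $\T$ into $\langle K\rangle$.
\end{proof}

\subsection{Groupoids}
All groupoids are locally compact, Hausdorff and \'etale, with compact unit space $\GU$. The source and range maps are $s$ and $r$, and $\CG_u=s^{-1}(u)$.

\begin{defn}[\cite{LMW}]
The groupoid $\CG$ is \emph{fiberwise supramenable} if, for every $u\in\GU$, every nonempty $E\subseteq\CG_u$, every compact $K\subseteq\CG$ and every $\eps>0$, some nonempty finite $F\subseteq E$ satisfies \eqref{eq:folner}.
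\end{defn}

Let $\CP$ be the convex set of nonnegative $\xi\in C_c(\CG)$ with $\sum_{\gamma\in\CG_u}\xi(\gamma)=1$ for all $u$. For a function $\xi$ that is summable on each source fiber, put
\[
 V_\xi(g)=\sum_{\gamma\in\CG_{r(g)}}|\xi(\gamma)-\xi(\gamma g)|.
\]
The function $V_\xi$ is continuous when $\xi\in C_c(\CG)$. The groupoid is \emph{topologically amenable} if, for every compact $K\subseteq\CG$ and every $\eps>0$, some $\xi\in\CP$ has $V_\xi<\eps$ on $K$. Inverting arrows turns such functions into an approximate invariant continuous mean; see \cite{ADR}.

\section{Spread walks}\label{sec:spread}

Injectivity is hard to maintain in a construction that erases information. We therefore replace it by a condition on conditional probabilities. In this section $\Gamma$ is finitely generated.

\begin{defn}
Let $C\geq1$ and $c>0$. A \emph{$(C,c)$-spread walk} of duration $N$ is a sequence of $\Gamma$-valued random variables $X_0=1,X_1,\dots,X_N$ on a finite probability space, adapted to a filtration $(\CF_t)$ with $\CF_0$ trivial, such that $d(X_{t-1},X_t)\leq C$ for all $t$ and
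\begin{equation}\label{eq:spread}
 \PP(X_t=x\mid\CF_s)\leq2^{-c(t-s)}\qquad(0\leq s<t\leq N,\ x\in\Gamma).
\end{equation}
\end{defn}

\begin{thm}\label{thm:spread}
The following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Gamma$ is not supramenable.
\item For some $C$ and $c$, there are $(C,c)$-spread walks of arbitrarily long duration.
\item $\T$ has a bi-Lipschitz embedding into $\Gamma$.
\end{enumerate}
\end{thm}
\begin{proof}
The implication (iii)$\Rightarrow$(i) is Proposition~\ref{prop:KMR}. For (i)$\Rightarrow$(ii), take an injective Lipschitz map $\T\to\Gamma$, translate it so that the root goes to $1$, and follow a uniformly random branch. This gives $c=1$.

Assume (ii). Choose $\sigma\geq2$ with $|B(x,r)|\leq\sigma^r$ for all $r\geq0$. Put $\kappa=c/(2\log_2\sigma)$ and $q=4C/\kappa$. Then choose an integer $b$ so large that $\kappa b\geq2$ and
\begin{equation}\label{eq:b}
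 \sum_{n\geq1}4^n2^{-cbn/2}\leq\frac12,\qquad
 \sum_{n\geq1}4^n\,2^{qn}\sigma^{(q+1)n}\,2^{-cbn}\leq\frac12.
\end{equation}
Fix $N$, take a spread walk of duration $bN$, and put $Y_m=X_{bm}$. A \emph{history at time $m$} is an atom $h$ of $\CF_{bm}$ of positive probability, and $y(h)$ is the value of $Y_m$ on it.

For a sequence $O=(O_n)_{n\geq1}$ of subsets of $\Gamma$, define
\[
 W(h,O)=\sum_{n=1}^{N-m}4^n\,\PP(Y_{m+n}\in O_n\mid h),
\]
and let $O^+=(O_{n+1})_{n\geq1}$. Unions of sequences are taken termwise. If $m<N$, the conditional average of $1_{O_1}(y(h'))+W(h',O^+)$ over the histories $h'\subseteq h$ at time $m+1$ equals $W(h,O)/4$. Hence:
\begin{equation}\label{eq:child}
 \text{if }W(h,O)\leq2,\text{ then some such $h'$ has } y(h')\notin O_1\text{ and }W(h',O^+)\leq1.
\end{equation}

We claim that if $h$ is a history at time $m$ and $W(h,O)\leq1$, then there is $\varphi\colon\T_{N-m}\to\Gamma$ such that $\varphi(\varnothing)=y(h)$, $\varphi(v)\notin O_{|v|}$ for $v\neq\varnothing$, and
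\begin{equation}\label{eq:bilip}
 d_\T(v,w)\leq d(\varphi(v),\varphi(w))\leq Cb\,d_\T(v,w)\qquad\text{for all }v,w.
\end{equation}
The claim is trivial for $m=N$, and we argue by downward induction.

Let $A_n=B(y(h),\kappa bn)$. Since $|A_n|\leq2^{cbn/2}$, \eqref{eq:spread} and \eqref{eq:b} give $W(h,A)\leq1/2$. Apply \eqref{eq:child} to $O\cup A$, and then apply the induction hypothesis. This defines $\varphi$ on the set $\T^0$ of words in $\T_{N-m}$ that begin with $0$, with $\varphi(v)\notin O_{|v|}\cup A_{|v|}$.

Now put
\[
 D_n=\bigcup_{v\in\T^0}B\bigl(\varphi(v),|v|+n\bigr).
\]
On $h$ we have $d(Y_{m+n},y(h))\leq Cbn$. So if $v\in\T^0$ and $|v|>qn$, then
\[
 d(Y_{m+n},\varphi(v))>\kappa b|v|-Cbn\geq|v|+2Cbn-Cbn\geq|v|+n.
\]
Therefore only the vertices with $|v|\leq qn$ contribute to $\PP(Y_{m+n}\in D_n\mid h)$. There are at most $2^{qn}$ of them, and each of their balls has at most $\sigma^{(q+1)n}$ points. By \eqref{eq:spread} and \eqref{eq:b}, we get $W(h,D)\leq1/2$.

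Apply \eqref{eq:child} to $O\cup A\cup D$, and use the induction hypothesis to define $\varphi$ on the words that begin with $1$. The upper bound in \eqref{eq:bilip} holds on every edge, and hence everywhere. The lower bound holds within each of the two subtrees by induction. It holds for pairs containing the root because $A$ is avoided, and for pairs in different subtrees because $D$ is avoided. This proves the claim.

Taking $m=0$ and all $O_n$ empty, we obtain maps $\T_N\to\Gamma$ that satisfy \eqref{eq:bilip} and send the root to $1$. The constants do not depend on $N$, so K\"onig's lemma gives (iii).
\end{proof}

\section{Products of groups of exponential growth}\label{sec:product}

\subsection{Branching families}
Intervals in this section are intervals of integers.

\begin{defn}
Let $B$ be a finite subset of a group. A \emph{branching family} of length $m$, with \emph{branching set} $D\subseteq[1,m]$, is a nonempty set $R\subseteq B^m$ with the following properties, where a prefix means a prefix of a word in $R$.
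\begin{enumerate}[label=(\roman*)]
\item Each prefix of length $k-1$ extends to exactly two prefixes of length $k$ if $k\in D$, and to exactly one otherwise.
\item Distinct prefixes of the same length have distinct products.
\end{enumerate}
For $\rho\in R$, the letters $\rho_k$ with $k\in D$ are the \emph{branching letters} of $\rho$.
\end{defn}

If $\rho$ is uniformly distributed in $R$, then
\begin{equation}\label{eq:entropy}
 \PP(\rho_1\cdots\rho_l=x\mid\rho_1,\dots,\rho_k)\leq2^{-|D\cap(k,l]|}\qquad(0\leq k<l\leq m).
\end{equation}
A branching family can be restricted to a subinterval $I$, by fixing a prefix that ends just before $I$ and discarding the letters after $I$. The result is a branching family with branching set $D\cap I$, suitably renumbered.

\begin{lemma}\label{lem:dense}
Let $\Gamma$ be finitely generated of exponential growth, and let $0<\theta<1$. There is a finite $B\subseteq\Gamma$ such that, for every $N$, some branching family in $B^N$ has $|D|\geq(1-\theta)N$.
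\end{lemma}
\begin{proof}
Choose $b$ with $b\log\lambda-\log2\geq(1-\theta)\log|\Sph_b|>0$, and let $B=\Sph_b$. Cut the normal form of each element of $\Sph_{bN}$ into $N$ blocks of length $b$. By \eqref{eq:fekete}, this gives at least $\lambda^{bN}$ words in $B^N$. They satisfy (ii), because prefixes of normal forms are normal forms.

We prune this set in stages $k=N,N-1,\dots,1$. At stage $k$, sort the surviving words into two classes, according to whether their prefix of length $k-1$ has several surviving extensions of length $k$ or only one. Keep a class that contains at least half of the words, and put $k$ in $D$ if it is the first class. Later stages delete all words with a given shorter prefix, so they preserve what was arranged at stage $k$.

At the end, at least $2^{-N}\lambda^{bN}$ and at most $|B|^{|D|}$ words survive. Hence $|D|\geq(1-\theta)N$. Discarding surplus extensions gives (i).
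\end{proof}

\begin{lemma}\label{lem:deserts}
Let $\Gamma$ be finitely generated of exponential growth. There is a finite $B\subseteq\Gamma$ such that, for every $m\geq1$, there are a branching family in $B^m$, with branching set $D$, and a set $Z\subseteq[1,m]$ with the following properties.
\begin{enumerate}[label=\textup{(Z\arabic*)}]
\item $|I\cap D|\geq|I|/2$ for every interval $I\subseteq[1,m]$ that is not contained in $Z$.
\item $|I\cap Z|<|I|/8$ for every interval $I\subseteq[1,m]$ that contains $1$ or $m$.
\end{enumerate}
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:dense} with $\theta=1/300$ and $N=2m$. For $A\subseteq[1,N]$, let $A^\alpha$ be the union of all intervals $I\subseteq[1,N]$ with $|I\cap A|\geq\alpha|I|$. A minimal cover of $A^\alpha$ by such intervals has multiplicity at most two, so $|A^\alpha|\leq2|A|/\alpha$.

Put $Z=([1,N]\setminus D)^{1/2}$ and $Z'=Z^{1/8}$. Then $|Z'|\leq64\theta N<m/2$. Hence there is $t\in[1,m]$ such that neither $t$ nor $t+m-1$ lies in $Z'$. Restrict the family, and the sets $D$ and $Z$, to $[t,t+m-1]$. An interval containing a point outside $Z$ satisfies the inequality in (Z1). An interval containing a point outside $Z'$ satisfies the inequality in (Z2).
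\end{proof}

We call the maximal intervals in $Z$ the \emph{deserts}. By (Z2), neither $1$ nor $m$ lies in a desert.

\subsection{Crossing deserts}
Let $\Gamma_1$ and $\Gamma_2$ be as in Theorem~\ref{thm:A}. Take $B_i\subseteq\Gamma_i$ from Lemma~\ref{lem:deserts}, and add the identity to it. For each $i$ and $m$, fix one family as in that lemma, together with its sets $D$ and $Z$.

Our walk keeps two finite strings, where string $i$ has letters in $B_i$. Its position in $\Gamma_1\times\Gamma_2$ is the pair of products of the strings. In one step, each string gains a letter at its end, loses its last letter, or is left alone.

For $i\in\{1,2\}$ and $n\geq1$ we define a routine $\mathsf M_i(n)$. Write $j=3-i$. A \emph{call} of $\mathsf M_i(n)$ receives $n$ letters from $B_i$, called its \emph{payload}. It draws a word $\rho$, called its \emph{own word}, uniformly from the chosen family of length $2n$ in $\Gamma_j$. The own words of different calls are independent. The net effect of the call will be to extend string $i$ by the payload and string $j$ by $\rho$.

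The call goes through the indices $k=1,\dots,2n$ in order.
\begin{itemize}
\item When it reaches a desert $J$, it calls $\mathsf M_j(|J|)$ with payload $(\rho_k)_{k\in J}$. This extends string $j$ by those letters. It also extends string $i$ by $2|J|$ letters, which become \emph{debris} of the present call.
\item At an index $k\notin Z$, it makes a single step, called \emph{ordinary}, that appends $\rho_k$ to string $j$. If any of its debris remains, this step also deletes the last letter of string $i$. Otherwise the step is called \emph{free}. At its last $n$ free steps, the call appends the payload letters to string $i$ in order. At earlier free steps it leaves string $i$ alone.
\end{itemize}
By (Z2), every desert has $|J|<n/4$, so the recursion terminates. Payload letters are appended only when there is no debris, so the letters deleted at ordinary steps are always debris. The order and the type of the steps do not depend on the values of the letters.

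\begin{lemma}\label{lem:routine}
Every call of $\mathsf M_i(n)$ has the following properties. Steps of nested calls count as steps of the given call.
\begin{enumerate}[label=\textup{(\alph*)}]
\item It has at least $n$ free steps of its own, and its last step is one of them. Hence it has the stated net effect. Its duration $\tau$ satisfies $2n\leq\tau\leq3n$.
\item For $1\leq e\leq\tau$, at least $e/4$ payload letters are appended in its last $e$ steps.
\item For $1\leq t\leq\tau$, at least $t/16$ branching letters of $\rho$ are appended in its first $t$ steps.
\item For $0\leq s<t\leq\tau$, there is a call in progress at step $t$, either the given call or a nested one, such that at least $(t-s)/32$ branching letters of its own word are appended in steps $s+1,\dots,t$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $n$, so all four statements hold for nested calls. Put $m=2n$.

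(a) Let $k\notin Z$ and $I=[k,m]$. We first show that
\begin{equation}\label{eq:free}
 \text{at least $|I|/2$ free steps have their index in $I$.}
\end{equation}
Let $k_0-1$ be the index of the last free step before index $k$, with $k_0=1$ if there is none. Put $I_0=[k_0,m]$. There is no debris when $I_0$ begins, and $2|I_0\cap Z|$ letters of debris are created during $I_0$. Each ordinary step that is not free deletes one of them. By (Z2), the number of free steps in $I_0$ is therefore at least
\[
 |I_0|-3|I_0\cap Z|\geq|I_0|/2\geq|I|/2.
\]
By the choice of $k_0$, they all lie in $I$. This proves \eqref{eq:free}.

Taking $k=1$ gives at least $n$ free steps. Taking $k=m$ shows that the last step is free, so no debris remains. A desert $J$ takes between $2|J|$ and $3|J|$ steps. Thus $m\leq\tau\leq m+2|Z|\leq3n$.

(b) Let $k$ be the index of the first ordinary step among the last $e$ steps, and put $I=[k,m]$. Any of these $e$ steps that come before it belong to a desert $J$ ending at $k-1$. Applying (Z2) to $J\cup I$ gives $|J|<|I|/7$. Hence
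\[
 e\leq\tfrac37|I|+|I|+2|I\cap Z|\leq2|I|.
\]
By \eqref{eq:free}, and since $|I|/2\leq n$, at least $|I|/2\geq e/4$ payload letters are appended during $I$.

For (c) and (d) we use the following estimate, valid whenever $s<t'$ and step $t'$ is ordinary:
\begin{equation}\label{eq:own}
 \text{at least $(t'-s)/8$ branching letters of $\rho$ are appended in steps $s+1,\dots,t'$.}
\end{equation}
Indeed, these steps consist of ordinary steps, complete nested calls, and possibly a final part of one nested call. By (a) and (b) for the nested calls, they append at least $(t'-s)/4$ letters of $\rho$. The indices of these letters form an interval that is not contained in $Z$. So \eqref{eq:own} follows from (Z1).

(c) The first step is ordinary. Let $t'\leq t$ be the last ordinary step up to time $t$, and let $k$ be its index, so that $k\leq t'$. If $t>t'$, then the remaining steps belong to a desert $J$ beginning at $k+1$. By (Z2), we have $|J|<k/7$, and so $t-t'\leq3|J|\leq t'$. In all cases $t'\geq t/2$. Now apply \eqref{eq:own} with $s=0$.

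(d) If steps $s+1,\dots,t$ all belong to one nested call, use (d) for that call. Otherwise they include an ordinary step, because distinct deserts are separated by indices outside $Z$. Let $t'$ be the last ordinary step among them. By \eqref{eq:own}, at least $(t'-s)/8$ branching letters of $\rho$ are appended. If $t>t'$, then steps $t'+1,\dots,t$ form an initial part of a nested call. By (c), at least $(t-t')/16$ branching letters of that call's own word are appended. The larger of the two bounds is at least $(t-s)/32$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Start with two empty strings, and call $\mathsf M_1(n)$ with a payload of identity letters. Let $X_t$ be the position after $t$ steps, and let $\CF_t$ be generated by the letters appended up to then. The walk lasts at least $2n$ steps, and the size of a step is bounded by a constant $C$ that depends only on $B_1$ and $B_2$. Since the schedule is deterministic, $\CF_t$ is generated by a fixed initial segment of each own word.

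Fix $s<t$, and let $\rho$ be the own word of the call given by Lemma~\ref{lem:routine}(d). Let $k$ and $l$ be the numbers of its letters appended by times $s$ and $t$. None of these letters has been deleted, because the call is in progress at step $t$. They also occupy consecutive places in their string, because a nested call appends its payload only when it has no debris. So one coordinate of $X_t$ has the form
\[
 g\,\rho_1\cdots\rho_l\,g',
\]
where $g$ and $g'$ are functions of the own words of the other calls.

Condition on all those words and on $\rho_1,\dots,\rho_k$. This conditioning is finer than $\CF_s$. By independence and \eqref{eq:entropy}, every value of $X_t$ has conditional probability at most $2^{-(t-s)/32}$. Thus $(X_t)$ is a $(C,1/32)$-spread walk. Since $n$ is arbitrary, Theorem~\ref{thm:spread} completes the proof.
\end{proof}

\section{Invariant integrals}\label{sec:integrals}

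A group $\Gamma$ acts on functions by $(gf)(x)=f(g^{-1}x)$. For a nonzero bounded $f\geq0$, let $\ell^\infty(\Gamma,f)$ be the space of real functions $h$ such that $|h|$ is dominated by a finite sum of translates of $f$. An \emph{invariant integral} for $f$ is a positive $\Gamma$-invariant linear functional $I$ on this space with $I(f)=1$. By \cite{Mo}, the group has the fixed-point property for cones exactly when every such $f$ has an invariant integral.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Sufficiency is known \cite{Je,Mo}, and we recall the argument. Fix $x_0$ with $f(x_0)>0$. For a finite symmetric $S\subseteq\Gamma$ and $\eps>0$, the sum
\[
 J_{S,\eps}(h)=\sum_{g\in\langle S\rangle}e^{-\eps|g|}h(gx_0)
\]
converges for all bounded $h$, by subexponential growth. If $h\geq0$, translating $h$ by an element of $S$ changes this sum by a factor between $e^{-\eps}$ and $e^\eps$. An ultralimit of $J_{S,\eps}/J_{S,\eps}(f)$, as $S$ increases and $\eps\to0$, is an invariant integral for $f$.

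For necessity, suppose that a subgroup $\Lambda=\langle S\rangle$ has growth rate $\lambda>1$. For $y\in\Lambda\setminus\{1\}$, let $\ell(y)\in S$ be the first letter of its normal form, and call $p(y)=\ell(y)^{-1}y$ its parent. This makes $\Lambda$ a rooted tree. Write $y\succeq x$ if $y$ is $x$ or a descendant of $x$. In that case $y=zx$ with $|y|=|z|+|x|$.

For $0<a<1/\lambda$, put
\[
 P(a)=\sum_{y\in\Lambda}a^{|y|},\qquad \nu_a(x)=\frac1{P(a)}\sum_{y\succeq x}a^{|y|}.
\]
Then $\nu_a(1)=1$, $\nu_a(x)\leq a^{|x|}$, and
\[
 \nu_a(x)=\frac{a^{|x|}}{P(a)}+\sum_{p(y)=x}\nu_a(y).
\]
By \eqref{eq:fekete}, $P(a)\to\infty$ as $a\uparrow1/\lambda$. A subsequential pointwise limit $\nu$ of the $\nu_a$ therefore satisfies
\[
 \nu(1)=1,\qquad 0\leq\nu(x)\leq\lambda^{-|x|},\qquad \nu(x)=\sum_{p(y)=x}\nu(y).
\]

Define $f(x)=\lambda^{|x|}\nu(x)$ on $\Lambda$, and $f=0$ elsewhere. Then $0\leq f\leq1$ and $f(1)=1$. For $t\in S$, let $f_t$ agree with $f$ on $\{y:\ell(y)=t\}$ and vanish elsewhere. We have
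\[
 \sum_{t\in S}f_t\leq f,\qquad\sum_{t\in S}t^{-1}f_t=\lambda f.
\]
An invariant integral for $f$ would give $\lambda=\sum_tI(f_t)\leq I(f)=1$, which is false.
\end{proof}

\section{Fiberwise supramenability and topological amenability}\label{sec:groupoids}

We first prove a version of Theorem~\ref{thm:C} for a single measure. The main step is to slice each fiber into pieces on which the Radon--Nikodym cocycle has bounded oscillation. On such a piece, unweighted F\o lner sets suffice.

\begin{lemma}\label{lem:measured}
Let $\CG$ be fiberwise supramenable, let $m$ be a Radon probability measure on a compact set $K\subseteq\CG$, and let $\eps>0$. Then $\int V_\xi\,dm<\eps$ for some $\xi\in\CP$.
\end{lemma}
\begin{proof}
\emph{Step 1: a quasi-invariant measure.}
Cover $K$ by relatively compact open bisections $U_1,\dots,U_d$, where the list contains $\GU$ and is closed under inversion. Put $U=\bigcup_iU_i$, and let $\CH=\bigcup_nU^n$, which is an open subgroupoid. Let $\theta_i\colon s(U_i)\to r(U_i)$ be the homeomorphism induced by $U_i$. Define $m_0=\frac12(s_*m+r_*m)$ and
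\[
 \mu=\sum_{n\geq0}(2d)^{-n}\sum_{i_1,\dots,i_n}(\theta_{i_n}\circ\cdots\circ\theta_{i_1})_*m_0,
\]
where each measure is restricted to the relevant domain before it is pushed forward. Then $m_0\leq\mu$, $\mu(\GU)\leq2$ and $(\theta_i)_*\mu\leq2d\,\mu$.

So $\mu$ is quasi-invariant for $\CH$, which is covered by countably many open bisections. There are therefore a conull $\CH$-invariant Borel set $X\subseteq\GU$ and a Borel homomorphism $\Delta\colon\CH|_X\to(0,\infty)$ such that $|\log\Delta|\leq\log(2d)$ on $U$ and
\begin{equation}\label{eq:mtp}
 \int_X\sum_{\gamma\in\CH_u}\Phi(\gamma^{-1})\,d\mu(u)=\int_X\sum_{\gamma\in\CH_u}\Phi(\gamma)\Delta(\gamma)\,d\mu(u)
\end{equation}
for every Borel function $\Phi\geq0$.

\emph{Step 2: a random partition of each fiber.}
Fix $T,\delta>0$, and a sequence $(r_n)_{n\geq0}$ that takes every nonnegative integer value infinitely often. For $u\in X$, make $\CH_u$ a connected graph by joining $\gamma$ to the points of $U\gamma$. Its degrees are at most $d$. Choose $\zeta$ uniformly in $[0,T)$, and divide $\CH_u$ into the \emph{slabs}
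\[
 \{\gamma:kT\leq\log\Delta(\gamma)+\zeta<(k+1)T\},\qquad k\in\Z.
\]
Two given adjacent vertices lie in different slabs with probability at most $\log(2d)/T$.

In each slab $E_0$, perform the following rounds. In round $n$, a \emph{candidate} is a nonempty set $F\subseteq E_n$ of diameter at most $r_n$ in $\CH_u$ with $|UF\cap E_n|\leq(1+\delta)|F|$. Give the candidates independent uniform labels in $[0,1]$. Choose $F$ if its label exceeds that of every other candidate $F'$ with $UF\cap UF'\neq\emptyset$. Each chosen $F$ becomes a \emph{tile}, and the points of $(UF\cap E_n)\setminus F$ become the \emph{exceptional points} of that tile. Remove all these sets $UF\cap E_n$ from $E_n$ to obtain $E_{n+1}$.

Almost surely, $E_\infty=\bigcap_nE_n$ is empty. To see this, fix a nonempty finite set $F$. In each round in which $F$ is a candidate and $r_n$ equals its diameter, $F$ is chosen with conditional probability bounded away from zero. So almost surely there are only finitely many such rounds, and this holds simultaneously for all $F$. If $E_\infty$ were nonempty, fiberwise supramenability would give a nonempty finite $F\subseteq E_\infty$ with $|UF\cap E_\infty|\leq(1+\delta)|F|$. Since $UF$ is finite, $UF\cap E_n=UF\cap E_\infty$ for all large $n$. Then $F$ would be a candidate in infinitely many such rounds, a contradiction.

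We obtain a random partition of $\CH_u$ into tiles and exceptional singletons. Let $Q(\gamma)$ denote the cell of $\gamma$. Two adjacent points that lie in the same slab and are not exceptional belong to the same tile.

Right multiplication by $g\in\CH|_X$ is a graph isomorphism $\CH_{r(g)}\to\CH_{s(g)}$ that changes $\log\Delta$ by a constant. It therefore carries the law of the construction in one fiber to its law in the other. The law of finitely many rounds near a vertex depends only on a finite ball and the values of $\Delta$ on it. Hence the expectations below are Borel functions.

\emph{Step 3: exceptional points are rare.}
Let $e(u)$ be the probability that the unit $u\in\CH_u$ is exceptional. For $\gamma\in\CH_u$, put
\[
 \Phi(\gamma)=\EE\left[\frac{1\{u\text{ lies in a tile and $\gamma$ is an exceptional point of that tile}\}}{|Q(u)|}\right].
\]
Then $\sum_{\gamma\in\CH_u}\Phi(\gamma)\leq\delta$. By invariance under right multiplication, $\sum_{\gamma\in\CH_u}\Phi(\gamma^{-1})=e(u)$. If $\Phi(\gamma)>0$, then $\gamma$ and $u$ can lie in one slab, so $\Delta(\gamma)\leq e^T$. Now \eqref{eq:mtp} gives
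\[
 \int_X e\,d\mu\leq2\delta e^T.
\]

Define $\xi_0$ on $\CH_u$, for $u\in X$, as the expectation of the uniform probability measure on $Q(u)$. Put $\xi_0=0$ elsewhere. For $g\in U$ with $u=s(g)\in X$, right multiplication by $g$ carries $\xi_0|_{\CH_{r(g)}}$ to the expected uniform measure on $Q(g)\subseteq\CH_u$. Thus
\[
 V_{\xi_0}(g)\leq2\,\PP\bigl(Q(g)\neq Q(u)\bigr)\leq2\left(\frac{\log(2d)}T+e(s(g))+e(r(g))\right).
\]
Since $s_*m+r_*m\leq2\mu$, it follows that
\[
 \int V_{\xi_0}\,dm\leq\frac{2\log(2d)}T+8\delta e^T.
\]
Choose $T$, and then $\delta$, so that the right side is less than $\eps/2$.

\emph{Step 4: continuous approximation.}
Write $\|\eta\|=\int\sum_{\gamma\in\CG_u}|\eta(\gamma)|\,d\mu(u)$. By regularity of $\mu$, some nonnegative $\eta\in C_c(\CH)$ has $\|\eta-\xi_0\|<\eps/8$. Put $\sigma(u)=\sum_{\gamma\in\CG_u}\eta(\gamma)$ and
\[
 \xi=\frac{\eta}{\max(1,\sigma\circ s)}+(1-\sigma)_+1_{\GU}.
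\]
Then $\xi\in\CP$, and $\|\xi-\eta\|=\int|\sigma-1|\,d\mu\leq\|\eta-\xi_0\|$. Using $s_*m+r_*m\leq2\mu$ once more, we get
\[
 \int V_\xi\,dm\leq\int V_{\xi_0}\,dm+2\|\xi-\xi_0\|<\eps.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Fix a nonempty compact set $K$ and $\eps>0$. Since $V_\xi$ is convex in $\xi$, the set
\[
 \{\phi\in C(K,\mathbb R):\phi\geq V_\xi|_K\text{ for some }\xi\in\CP\}
\]
is convex. Suppose that it misses the open convex set $\{\phi:\max\phi<\eps\}$. The Hahn--Banach theorem then gives a Radon probability measure $m$ on $K$ with $\int V_\xi\,dm\geq\eps$ for all $\xi\in\CP$. This contradicts Lemma~\ref{lem:measured}. Hence some $\xi\in\CP$ has $V_\xi<\eps$ on $K$.
\end{proof}

\section{Applications}\label{sec:app}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
(1) Supramenability passes to subgroups by Proposition~\ref{prop:KMR}. So necessity follows from Theorem~\ref{thm:A}.

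For sufficiency, suppose that $\Gamma_2$ has local subexponential growth and that $\Gamma_1\times\Gamma_2$ is not supramenable. There is an injective $C$-Lipschitz map from $\T$ into $\Lambda_1\times\Lambda_2$, for some finitely generated subgroups $\Lambda_i\leq\Gamma_i$. We may assume that it sends the root to the identity. Let $(X_t,Y_t)$ be the image of a uniformly random branch. Then
\[
 \PP(X_t=x\mid\CF_s)\leq\bigl|B_{\Lambda_2}\bigl(1,C(t-s)\bigr)\bigr|\,2^{-(t-s)}.
\]
For some $b$, this is at most $2^{-(t-s)/2}$ whenever $t-s\geq b$. So $(X_{bt})_t$ gives spread walks in $\Lambda_1$ of every duration, with fixed constants. By Theorem~\ref{thm:spread}, the group $\Gamma_1$ is not supramenable.

(2) By Proposition~\ref{prop:KMR}, local subexponential growth implies supramenability. Both assertions now follow from (1).

(3) In a finitely generated branch group, the rigid stabilizer of a level with at least two vertices has finite index. It is a direct product of at least two isomorphic groups, which are finitely generated because they are quotients of it. If the branch group has exponential growth, then so does each factor, and Theorem~\ref{thm:A} applies. The converse was noted in (2).
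\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:E}]
Suppose that $\Gamma$ has exponential growth and embeds quasi-isometrically into a uniformly convex space $\mathcal B$. Then $\Gamma\times\Gamma$ embeds quasi-isometrically into the uniformly convex space $\mathcal B\oplus_2\mathcal B$. By Theorem~\ref{thm:A}, so does $\T$. Precompose with the self-map of $\T$ that repeats each letter $k$ times, which multiplies all distances by $k$. For large $k$, this gives a bi-Lipschitz embedding of $\T$. By Bourgain's theorem \cite{Bo}, no uniformly convex space admits one.
\end{proof}

Theorem~\ref{thm:A} also has a dynamical form. Kellerhals--Monod--R\o rdam \cite{KMR} proved that a countable group fails to be supramenable exactly when it has a free, minimal, purely infinite action on the noncompact Cantor set. By Corollary~\ref{cor:D}, for a finitely generated group $\Gamma$, the square $\Gamma\times\Gamma$ has such an action if and only if $\Gamma$ has exponential growth.

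We turn to groupoids. By Theorem~\ref{thm:C}, the minimal case of \cite[Theorem A]{LMW} is a special case of \cite[Theorem B]{LMW}. We also obtain the following.

\begin{thm}
Let $\CG$ be second countable and fiberwise supramenable. Then $C^*_r(\CG)$ is nuclear and satisfies the UCT. If $\CG$ is also minimal, principal and ample, with Cantor unit space, then $\CG$ is almost finite.
\end{thm}
\begin{proof}
By Theorem~\ref{thm:C}, the groupoid is topologically amenable. This gives nuclearity \cite{ADR} and the UCT \cite{Tu}.

Apply \eqref{eq:folner} with $E=\CG_u$, with $K$ increasing and $\eps\to0$. Push the uniform measures on the resulting sets $F$ forward by $r$. Any weak$^*$ cluster point is an invariant probability measure. By \cite[Theorem 1]{ET}, a second countable, minimal, principal, topologically amenable ample groupoid with Cantor unit space and an invariant probability measure is almost finite.
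\end{proof}

The last example shows that the analogue of (Q1) fails for groupoids.

\begin{eg}\label{eg:growth}
Let $\Omega\subseteq\{1,2\}^\Z$ be the subshift of sequences in which, for every $k\geq1$, every block of length $2\cdot4^k$ contains $k$ consecutive ones. Put
\[
 X=\{(\omega,x)\in\Omega\times\{1,2\}^{\Z_{\geq0}}:x_n\leq\omega_n\text{ for all }n\geq0\}.
\]
Shifting both sequences is a surjective local homeomorphism of $X$. Let $\CG$ be its Deaconu--Renault groupoid, which is ample. With the standard generators, the source fiber over $(\omega,x)$ is a tree with levels indexed by $\Z$. A vertex on level $n$ has one neighbor on level $n+1$ and $\omega_{n-1}$ neighbors on level $n-1$.

Define $\omega_n=1$ exactly when, for some $k$, the integer $n$ lies in one of the last $k$ residue classes modulo $4^k$. Then $\omega\in\Omega$. Since $\sum_kk4^{-k}=4/9$, we have $\prod_{0\leq i<n}\omega_i\geq2^{5n/9}$. So $\CG$ has exponential growth.

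To check fiberwise supramenability, let $E$ be a nonempty subset of a fiber. A given compact set $K$ moves vertices by at most some distance $R\geq1$. Join two points of $E$ when their distance is at most $R$. If a component of $E$ is finite, it satisfies \eqref{eq:folner}.

Otherwise, take an infinite component. It meets unboundedly many levels, because each band of finitely many levels has finite connected components. It therefore crosses unbranched paths of arbitrarily large length. Let $F$ be the intersection of $E$ with such a path. Then $|F|$ tends to infinity with the length of the path, while $|KF\setminus F|$ exceeds $|KF\cap E\setminus F|$ only by points outside $E$, and every point of $KF\cap E\setminus F$ lies within distance $R$ of an endpoint. So $|KF\cap E|-|F|$ is bounded in terms of $R$, and \eqref{eq:folner} holds for long paths.
\end{eg}

\begin{thebibliography}{KMR}

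\bibitem[ADR]{ADR} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable groupoids}, Monographies de L'Enseignement Math\'ematique 36, Geneva, 2000.

\bibitem[AB]{AB} A. Austad and C. B\"onicke, \emph{Growth conditions for \'etale groupoids: amenability and comparison}, arXiv:2605.16013.

\bibitem[BS]{BS} I. Benjamini and O. Schramm, \emph{Every graph with a positive Cheeger constant contains a tree with a positive Cheeger constant}, Geom. Funct. Anal. 7 (1997), 403--419.

\bibitem[Bo]{Bo} J. Bourgain, \emph{The metrical interpretation of superreflexivity in Banach spaces}, Israel J. Math. 56 (1986), 222--230.

\bibitem[Ch]{Ch} C. Chou, \emph{Elementary amenable groups}, Illinois J. Math. 24 (1980), 396--407.

\bibitem[CFW]{CFW} A. Connes, J. Feldman and B. Weiss, \emph{An amenable equivalence relation is generated by a single transformation}, Ergodic Theory Dynam. Systems 1 (1981), 431--450.

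\bibitem[CT]{CT} Y. de Cornulier and R. Tessera, \emph{Quasi-isometrically embedded free sub-semigroups}, Geom. Topol. 12 (2008), 461--473.

\bibitem[El]{El} G. Elek, \emph{Uniform local amenability implies property A}, Proc. Amer. Math. Soc. 149 (2021), 2573--2577.

\bibitem[ET]{ET} G. Elek and \'A. Tim\'ar, \emph{The almost finite--purely infinite dichotomy for minimal amenable ample groupoids}, arXiv:2610.06713.

\bibitem[GL]{GL} E. Glasner and C. Liu, \emph{Comparison and almost finiteness for actions of amenable groups}, arXiv:2609.23702.

\bibitem[Je]{Je} J. W. Jenkins, \emph{A fixed point theorem for exponentially bounded groups}, J. Funct. Anal. 22 (1976), 346--353.

\bibitem[Ka]{Ka} V. A. Kaimanovich, \emph{Amenability, hyperfiniteness, and isoperimetric inequalities}, C. R. Acad. Sci. Paris S\'er. I Math. 325 (1997), 999--1004.

\bibitem[KMR]{KMR} J. Kellerhals, N. Monod and M. R\o rdam, \emph{Non-supramenable groups acting on locally compact spaces}, Doc. Math. 18 (2013), 1597--1626.

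\bibitem[LMW]{LMW} C. Liu, X. Ma and J. Wu, \emph{Groupoid strict comparison for ample groupoids: fiberwise supramenability and topological amenability}, arXiv:2610.08511.

\bibitem[Ly]{Ly} R. Lyons, \emph{Random walks and the growth of groups}, C. R. Acad. Sci. Paris S\'er. I Math. 320 (1995), 1361--1366.

\bibitem[Mi]{Mi} J. S. Miller, \emph{Two notes on subshifts}, Proc. Amer. Math. Soc. 140 (2012), 1617--1622.

\bibitem[Mo]{Mo} N. Monod, \emph{Fixed points in convex cones}, Trans. Amer. Math. Soc. Ser. B 4 (2017), 68--93.

\bibitem[Ro]{Ro} J. M. Rosenblatt, \emph{Invariant measures and growth conditions}, Trans. Amer. Math. Soc. 193 (1974), 33--53.

\bibitem[Tu]{Tu} J.-L. Tu, \emph{La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory 17 (1999), 215--264.

\bibitem[Wa]{Wa} S. Wagon, \emph{The Banach--Tarski paradox}, Cambridge University Press, 1985.

\end{thebibliography}

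\end{document}
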